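\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\ind}{\mathbf 1_\Omega}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ext}{\mathrm E}
\newcommand{\En}{\mathfrak E}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\nrm}[2]{\lVert #1\rVert_{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Derivation of the incompressible Euler equations for a trapped plasma with ill-prepared data: The bulk and surface waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

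\begin{document}
\maketitle

\begin{abstract}
This paper concerns the quasineutral limit of a finite charge confined by an external potential in $\R^3$, described either by Newton's law or by the Vlasov--Poisson system. For well-prepared data, Barr\'e, Chiron, Goudon and Masmoudi \cite{BCGM} obtained the incompressible Euler equations in the equilibrium domain, and they left general data open. We treat ill-prepared data whenever the equilibrium charge is uniform on a strictly convex domain, which covers all quadratic traps. The initial velocity need be neither divergence free nor tangent to the boundary. We prove uniform Sobolev estimates for the cold plasma with its free boundary, identify the fast bulk and surface waves, and obtain convergence up to the life span of the Euler solution. For $N$ particles, the result holds in the same range of parameters as the well-prepared theory. The main tool is a generalized vorticity, modelled on that of Bardos, Liu and Titi \cite{BLT}, whose boundary component is measured with powers of the Neumann--Poincar\'e operator.

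\bigskip

{\noindent\bf Keywords:} Quasineutral limit, supercritical mean-field limit, ill-prepared data, free boundary, plasma oscillations, surface waves, Neumann--Poincar\'e operator.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We consider a cloud of identical charged particles in $\R^3$. They repel each other through the Coulomb kernel $g(x):=(4\pi|x|)^{-1}$ and are held together by an external potential $V$. The relevant physical scales are
\begin{align*}
 &\ell && \text{size of the cloud},\\
 &u_0 && \text{typical velocity},\\
 &\omega_p && \text{plasma frequency},
\end{align*}
and the quasineutral regime is $\eps:=u_0/(\ell\omega_p)\ll1$. In dimensionless variables, the positions $x_i$ and velocities $p_i$ of $N$ particles obey
\begin{equation}\label{eq:newton}
 \dot x_i=p_i,\qquad
 \dot p_i=-\frac1{\eps^2}\Bigl(\nabla V(x_i)+\frac1N\sum_{j\ne i}\nabla g(x_i-x_j)\Bigr).
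\end{equation}
The corresponding kinetic model is the Vlasov--Poisson system
\begin{equation}\label{eq:vp}
 \dt f+p\cdot\nabla_xf-\frac1{\eps^2}\nabla(V+g*\rho)\cdot\nabla_pf=0,
 \qquad \rho=\int f\,dp,\qquad \int\rho\,dx=1 .
\end{equation}
Throughout the paper we make the following assumption on the trap.
\begin{itemize}
\item[(H)] $V\in C^\infty(\R^3)$, and there is a bounded convex domain $\Omega$ of unit volume, whose boundary $\Gamma$ is smooth with positive principal curvatures, such that
\[
 \zeta_0:=V+g*\ind
\]
vanishes in $\overline\Omega$, is positive outside $\overline\Omega$, and satisfies $\liminf_{|x|\to\infty}\zeta_0>0$.
\end{itemize}
Thus $\ind$ is the equilibrium density. After a rescaling and the addition of a constant, every positive definite quadratic potential satisfies (H), with $\Omega$ an ellipsoid \cite[section 2.1]{BCGM}.

\bigskip

Our aim is to show that, as $\eps\to0^+$, the mean motion of the cloud is governed by the incompressible Euler equations
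\begin{equation}\label{eq:euler}
 \dt v+v\cdot\nabla v+\nabla\pi=0,\quad \dv v=0\quad\text{in }\Omega,
 \qquad v\cdot\nu=0\quad\text{on }\Gamma,
\end{equation}
even when the cloud carries fast waves with energy of order one. Here $\nu$ is the outer unit normal.

For well-prepared data, this limit was proved by Barr\'e, Chiron, Goudon and Masmoudi \cite{BCGM} for \eqref{eq:vp}, and by Rosenzweig and Serfaty \cite{RSlake} for \eqref{eq:newton} when $\eps N^{1/3}\to\infty$. Both works assume that the initial velocity is close to a divergence-free field tangent to $\Gamma$, and that the initial excess of potential energy tends to zero. There are then no fast waves.

Without a boundary, the fast waves are understood. Masmoudi \cite{Masmoudi} included them in the limit of the Vlasov--Poisson system on the torus and in the whole space with infinite charge. Loeper \cite{Loeper} did so for the periodic pressureless Euler--Poisson system. The case with both a boundary and fast waves is raised in the remark following Theorem 1.2 of \cite{BCGM}, where it is expected to require ``a fine description of boundary layers''. To our knowledge it has remained open, even for the ball.

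\bigskip

Our approach comes from the work of Bardos, Liu and Titi \cite{BLT} on the quasi-geostrophic limit in a channel. They complete the potential vorticity to a family of first-order quantities on which the singular operator acts pointwise, so that these can be differentiated in all directions without boundary conditions. The missing boundary traces are evolved as separate unknowns, and the solution is recovered by elliptic estimates.

We use the same scheme, with a {\bf generalized vorticity} made of the curl, the divergence and a corrected normal trace of the velocity and of the displacement. There is one essential difference. In \cite{BLT} the boundary unknowns are slow. Here they are fast, and they are driven by a nonlocal operator that does not commute with tangential derivatives. This operator is $\frac12+K$, where $K$ is the Neumann--Poincar\'e operator of $\Gamma$. On a strictly convex surface $K$ is elliptic of order $-1$, and we use its inverse in place of the tangential derivatives.

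\subsection{Quasineutral limit and boundary layer}\label{sec:context}

We recall only the works closest to ours.

\bigskip

Grenier \cite{Grenier} described the plasma oscillations in the periodic quasineutral limit for analytic data. Brenier \cite{Brenier00} derived the Euler equations from nearly monokinetic data by the modulated energy method. The treatment of ill-prepared data in \cite{Masmoudi,Loeper} relies on filtering the oscillations; see Schochet \cite{Schochet} for the general theory. In the cold periodic problem, the divergence of the velocity and the density form a pointwise oscillator, and the estimates of \cite{Loeper} already exploit this. For ions bounded by a material wall, boundary layers do occur \cite{GHR}.

\bigskip

For particles, Duerinckx and Serfaty \cite[Appendix]{Serfaty} obtained the monokinetic mean-field limit at fixed $\eps$. Han-Kwan and Iacobelli \cite{HI} combined it with the quasineutral limit on the torus, and Rosenzweig \cite{Rosenzweig} reached the range $\eps N^{1/3}\to\infty$. Traps, nonuniform equilibria and Riesz interactions are treated in \cite{RSlake}, where the optimality of this range is also discussed. See \cite{Survey} for a recent survey and \cite{BCY} for magnetized dynamics.

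\bigskip

The linear bulk and surface modes of a trapped cold plasma are well known in physics \cite{DO}. We show that they describe the nonlinear dynamics as well. The edge of the plasma moves by $O(\eps)$ with a velocity of order one, and once this motion is factored out no boundary layer remains.

\subsection{Main results}\label{sec:results}

Let $P$ be the Leray projector of $L^2(\Omega;\R^3)$ onto the divergence-free fields tangent to $\Gamma$, and let $Q:=I-P$ be the projector onto gradients. We fix an integer $s\ge4$ and data
\begin{equation}\label{eq:data}
 \xi_\inn,\ U_\inn\in H^s(\Omega;\R^3),\qquad \xi_\inn=Q\xi_\inn .
\end{equation}
No condition is imposed on $\Gamma$. Let $v\in C([0,T^*);H^s(\Omega))$ be the maximal solution of \eqref{eq:euler} with $v(0)=PU_\inn$; see \cite{Temam}.

We first study the cold plasma, that is, the pressureless Euler--Poisson system with a vacuum boundary. Its flow map $X(t):\Omega\to\R^3$ solves
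\begin{equation}\label{eq:cold}
 \ddot X=-\frac1{\eps^2}\bigl(\nabla V+\nabla g*X_\#\ind\bigr)\circ X,
 \qquad X(0)=\Id+\eps\xi_\inn,\quad \dot X(0)=U_\inn ,
\end{equation}
where $\#$ denotes the push-forward. An initial displacement of size $\eps$ carries a potential energy of order one. Taking it to be a gradient is a choice of labels, since any density is the image of $\ind$ under a gradient map \cite{Brenier91}.

\begin{thm}[Uniform-in-$\eps$ estimate]\label{thm:uniform}
Assume {\rm(H)} and \eqref{eq:data}, and let $T<T^*$. There are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, problem \eqref{eq:cold} has a solution on $[0,T]$ of the form
\begin{equation}\label{eq:factor}
 X=(\Id+\eps\xi)\circ\varphi,\qquad \dot X=U\circ\varphi .
\end{equation}
Here $\varphi(t)$ is a volume-preserving diffeomorphism of $\overline\Omega$, $\xi=Q\xi$, and
\begin{equation}\label{eq:uniform}
 \sup_{0\le t\le T}\bigl(\nrm{\xi(t)}{H^s(\Omega)}+\nrm{U(t)}{H^s(\Omega)}\bigr)\le C .
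\end{equation}
\end{thm}
\begin{proof}
See section \ref{sec:uniform}.
\end{proof}

The fast waves are generated by the operator
\begin{equation}\label{def:A}
 AF:=\bigl(\nabla\Delta^{-1}\dv(\ind F)\bigr)\big|_\Omega ,
\end{equation}
where $\Delta^{-1}=-g*$ is the inverse Laplacian in $\R^3$. We put $\omega:=A^{1/2}$ on gradient fields. Its eigenvalues are the bulk frequency $1$ and a sequence of surface frequencies tending to $1/\sqrt2$. For the ball the latter are $\sqrt{l/(2l+1)}$, $l\ge1$.

\begin{thm}[Convergence of the slow and fast waves]\label{thm:waves}
The solution in Theorem \ref{thm:uniform} satisfies
\begin{equation}\label{eq:rate}
 \sup_{0\le t\le T}\nrm{PU(t)-v(t)}{L^2(\Omega)}\le C\eps .
\end{equation}
Moreover, as $\eps\to0^+$,
\[
 PU\to v\quad\text{and}\quad e^{-it\omega/\eps}(QU+i\omega\xi)\to Z
 \qquad\text{in }C([0,T];H^{s-1}(\Omega)),
\]
where $Z$ is the unique solution in $L^\infty(0,T;H^s(\Omega))$ of the averaged equation \eqref{eq:limit} below. The norm $\nrm{Z(t)}{L^2(\Omega)}$ is constant in time.
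\end{thm}
\begin{proof}
See section \ref{sec:part1}.
\end{proof}

The waves therefore persist, but they do not act on the mean flow.

\bigskip

We now return to \eqref{eq:newton} and \eqref{eq:vp}. Let $f$ be either
\begin{itemize}
\item the empirical measure $\frac1N\sum_i\delta_{(x_i,p_i)}$ of a solution of \eqref{eq:newton}, with $N\ge3$ and distinct initial positions; or
\item a nonnegative, compactly supported $C^1$ solution of \eqref{eq:vp} on $[0,T]$, in which case we set $N=\infty$.
\end{itemize}
Let $\rho$ be its spatial marginal and $j:=\int p\,f(\cdot,dp)$ its current. With a fixed extension operator $\Ext$ from $\Omega$ to $\R^3$, define
\begin{gather}
 Y:=\Id+\eps\Ext\xi,\qquad \bar\rho:=Y_\#\ind,\qquad \bar u:=(\Ext U)\circ Y^{-1},\label{def:bar}\\
 \mathcal F:=\frac12\iint_{x\ne y}g(x-y)\,d(\rho-\bar\rho)(x)\,d(\rho-\bar\rho)(y)+2N^{-2/3},\label{def:F}\\
 \mathcal H:=\frac12\int|p-\bar u(x)|^2\,df+\frac{\mathcal F}{\eps^2}+\frac1{\eps^2}\int\zeta_0\circ Y^{-1}\,d\rho .\label{def:H}
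\end{gather}
The three terms of $\mathcal H$ are nonnegative (see \eqref{eq:coercive}), and $\mathcal H(0)$ depends only on the initial data.

\begin{thm}[Convergence of the kinetic and particle systems]\label{thm:kinetic}
Assume {\rm(H)} and \eqref{eq:data} with $s\ge5$, and let $T<T^*$. There are $\eps_0,C>0$, independent of $N$ and $f$, such that for $0<\eps\le\eps_0$
\begin{equation}\label{eq:H}
 \sup_{0\le t\le T}\mathcal H(t)\le C\,\mathcal H(0).
\end{equation}
If $h\in C^1(\R^6)$ vanishes for large $|x|$ and $\nabla_ph$ is bounded, then
\begin{equation}\label{eq:test}
 \sup_{0\le t\le T}\Bigl|\int h\,df(t)-\int_\Omega h(x,U(t,x))\,dx\Bigr|\le C_h\bigl(\mathcal H(0)^{1/2}+\eps\bigr).
\end{equation}
In particular, if $\eps\to0^+$ and $\mathcal H(0)\to0$, then $\rho\to\ind$ and $j\to v\ind$ in $\mathcal D'((0,T)\times\R^3)$.
\end{thm}
\begin{proof}
See section \ref{sec:part2}.
\end{proof}

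\begin{remark}
When $\xi_\inn=0$ and $QU_\inn=0$, the condition $\mathcal H(0)\to0$ is the preparation assumed in \cite{BCGM,RSlake}. Here $\xi_\inn$ and $QU_\inn$ are arbitrary. For example, take $\xi_\inn=0$, draw the $x_i(0)$ independently and uniformly in $\Omega$, and put $p_i(0)=U_\inn(x_i(0))$ for \emph{any} $U_\inn\in H^5(\Omega)$. The double integral in \eqref{def:F} has negative expectation, so $\mathbb E\,\mathcal H(0)\le2\eps^{-2}N^{-2/3}$. Hence the current converges in probability to the Euler solution with data $PU_\inn$ as $\eps\to0^+$ and $\eps N^{1/3}\to\infty$.
\end{remark}

\begin{remark}
The well-prepared theory of \cite{BCGM,RSlake} also covers other dimensions, non-convex supports, and nonuniform equilibria, for which the limit is the lake equation. We make no claim in those cases. Our proof uses the uniformity of the equilibrium to have a constant bulk frequency, and the positive curvature of $\Gamma$ to have $K$ elliptic.
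\end{remark}

Section \ref{sec:prelim} contains the notation, an expansion of the force, the reduction of \eqref{eq:cold} to a fixed domain, and the linear analysis. The uniform estimate is proved in section \ref{sec:uniform}, and the two convergence theorems in section \ref{sec:convergence}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and a Lemma on the force}\label{sec:notation}

We write $\nrm{\cdot}{k}$ for the norm of $H^k(\Omega)$, $|\cdot|_\sigma$ for the norm of $H^\sigma(\Gamma)$, and $\langle\cdot,\cdot\rangle$ for the $L^2(\Gamma)$ pairing. The operator $\Delta_D^{-1}$ inverts the Laplacian in $\Omega$ with zero Dirichlet data. The linear extension operator $\Ext$ is bounded from $H^k(\Omega)$ to $H^k(\R^3)$ for every $k$, and all extensions are supported in one fixed ball. Repeated indices are summed.

Since $\Omega$ is smooth and convex, the div-curl estimates
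\begin{align}
 \nrm Fk&\lesssim\nrm{\curl F}{k-1}+\nrm{\dv F}{k-1}+|F\cdot\nu|_{k-1/2},\label{eq:dc1}\\
 \nrm Fk&\lesssim\nrm{\curl F}{k-1}+\nrm{\dv F}{k-1}+|F\times\nu|_{k-1/2}\label{eq:dc2}
\end{align}
hold for $k\ge1$, and an $L^2$ field for which either right-hand side is finite belongs to $H^k$ \cite{ABDG}. We use freely the Moser product inequalities and the embeddings $H^3(\Omega)\subset W^{1,\infty}(\Omega)$ and $H^{5/2}(\Gamma)\subset W^{1,\infty}(\Gamma)$.

Let $\mathcal Q:=\nabla\Delta^{-1}\dv$ be the orthogonal projector of $L^2(\R^3;\R^3)$ onto gradients. By \eqref{def:A}, $A$ is the compression of $\mathcal Q$ to $\Omega$, so it is symmetric and nonnegative in $L^2(\Omega)$. By the regularity theory for transmission problems \cite[Chapter 4]{McLean}, $\mathcal Q$ is bounded on
\[
 \mathcal Y^m:=H^m(\Omega)\oplus H^m(\R^3\setminus\overline\Omega),\qquad m\ge0 .
\]
The space $\mathcal Y^m$ is an algebra for $m\ge2$.

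For a small displacement $\chi:\Omega\to\R^3$, put $Y=\Id+\Ext\chi$ and $\rho_\chi=Y_\#\ind$. Define
\[
 \Theta(\chi):=(V+g*\rho_\chi)\circ Y,\qquad
 \mathsf F(\chi):=\bigl((\nabla V+\nabla g*\rho_\chi)\circ Y\bigr)\big|_\Omega .
\]
Then $\Theta(0)=\zeta_0$, $\mathsf F(0)=0$, and
\begin{equation}\label{eq:Fgrad}
 (DY)^\top\mathsf F(\chi)=\nabla\Theta(\chi)\qquad\text{in }\Omega .
\end{equation}

\begin{lm}\label{lm:force}
Let $k\ge3$. There is $r_k>0$ such that, on the ball $\nrm\chi k<r_k$, the map $Y$ is a $C^1$ diffeomorphism of $\R^3$ with $|DY-I|\le1/10$, and the following hold.
\begin{itemize}
\item[\rm(i)] The map $\chi\mapsto\Theta(\chi)-\zeta_0$ is smooth, with bounded derivative, both into $H^k(\Omega)$ and into $C_b^{k-2}(\R^3\setminus\Omega)$.
\item[\rm(ii)] The map $\mathsf F$ is smooth into $H^k(\Omega)$, with bounded derivatives up to order three, and
\begin{equation}\label{eq:expand}
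 \mathsf F(\chi)=A\chi+B(\chi,\chi)+O(\nrm\chi k^3)\qquad\text{in }H^k(\Omega).
\end{equation}
Here $B$ is a bounded symmetric bilinear map on $H^k(\Omega)$, and
\begin{equation}\label{eq:tame}
 \nrm{B(\chi,\chi)}k\lesssim\nrm\chi3\nrm\chi k .
\end{equation}
\end{itemize}
\end{lm}

\begin{proof}
The assertion on $Y$ follows from the Sobolev embedding. The terms $V\circ Y-V$ and $\nabla V\circ Y-\nabla V$ have the stated smoothness because $V$ is smooth, and the quadratic part of the second one satisfies \eqref{eq:tame}. It remains to study
\[
 \psi:=(g*\rho_\chi)\circ Y,\qquad W_i:=(\partial_ig*\rho_\chi)\circ Y .
\]
Both lie in $\dot H^1(\R^3)\cap L^6(\R^3)$, since $\rho_\chi$ is bounded with compact support. Put $\mathbb M:=\det(DY)(DY)^{-1}(DY)^{-\top}$. We change variables in the weak forms of $-\Delta(g*\rho_\chi)=\rho_\chi$ and $-\Delta(\partial_ig*\rho_\chi)=\partial_i\rho_\chi$. For every test function $h$, this gives
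\[
 \int\mathbb M\nabla\psi\cdot\nabla h=\int_\Omega h,\qquad
 \int\mathbb M\nabla W_i\cdot\nabla h=-\int_\Omega(DY)^{-1}e_i\cdot\nabla h .
\]
Equivalently,
\begin{equation}\label{eq:neumann}
\begin{aligned}
 \nabla\psi+\mathcal Q\bigl((\mathbb M-I)\nabla\psi\bigr)&=\nabla g*\ind,\\
 \nabla W_i+\mathcal Q\bigl((\mathbb M-I)\nabla W_i\bigr)&=-\mathcal Q\bigl(\ind(DY)^{-1}e_i\bigr).
\end{aligned}
\end{equation}
The matrix $\mathbb M-I$ and the right-hand sides are analytic functions of $\chi\in H^k$ with values in $\mathcal Y^{k-1}$, and $\mathbb M=I$ at $\chi=0$. For small $r_k$, equations \eqref{eq:neumann} are solved by the same Neumann series in $L^2$ and in $\mathcal Y^{k-1}$. Hence $\nabla\psi$ and $\nabla W_i$ are analytic with values in $\mathcal Y^{k-1}$. The Sobolev inequalities, and a further reduction of $r_k$, give (i) and the smoothness in (ii).

Let $w_n$ be the term of degree $n$ in the expansion of $\nabla W_i$. Then $w_0\in\mathcal Y^m$ for all $m$, and
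\[
 w_1=-\mathcal Q(\mathbb M_1w_0+\ind l_1),\qquad
 w_2=-\mathcal Q(\mathbb M_1w_1+\mathbb M_2w_0+\ind l_2),
\]
where $\mathbb M_n$ and $l_n$ are homogeneous polynomials of degree $n$ in $D\Ext\chi$. Thus $\nrm{w_1}{\mathcal Y^m}\lesssim\nrm\chi{m+1}$ for $m\ge2$. Moser's inequality then gives $\nrm{w_2}{\mathcal Y^{k-1}}\lesssim\nrm\chi3\nrm\chi k$, which proves \eqref{eq:tame}.

Finally, for $x\in\Omega$,
\[
 \Theta(\chi)(x)=V(x+\chi(x))+\int_\Omega g\bigl(x-y+\chi(x)-\chi(y)\bigr)\,dy .
\]
Differentiating under the integral sign, and using $\nabla\zeta_0=0$ in $\Omega$, we get $D\Theta(0)\chi=-\dv g*(\ind\chi)$ in $\Omega$. By \eqref{eq:Fgrad}, $D\mathsf F(0)=A$.
\end{proof}

\subsection{Classical quasineutral approximation and the formulation in a fixed domain}\label{sec:fixed}

Formally, if the acceleration in \eqref{eq:cold} stays bounded, then the limit density is $\ind$. The limit flow is then a volume-preserving map of $\Omega$ whose acceleration is a gradient, which is \eqref{eq:euler}. For general data the acceleration is of order $1/\eps$, and we separate the volume-preserving part of the flow by the factorization \eqref{eq:factor}. This is Brenier's polar factorization \cite{Brenier91}. It was used in a similar way by Disconzi and Ebin \cite{DE} for drops with large surface tension.

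For $a=Pa$, define $G(a,F):=P(a\cdot\nabla QF)$. Since $\curl G(a,F)=\nabla a_j\times\partial_jQF$, estimate \eqref{eq:dc1} gives
\begin{equation}\label{eq:G}
 \nrm{G(a,F)}k\lesssim\nrm ak\nrm Fk,\qquad k\ge3 .
\end{equation}
Consider the following system in $\Omega$, with data $(\xi_\inn,U_\inn)$:
\begin{subequations}\label{sys:fixed}
\begin{gather}
 \dt\xi+a\cdot\nabla\xi=\frac1\eps QU+G(a,\xi),\label{eq:xi}\\
 \dt U+a\cdot\nabla U=-\frac1{\eps^2}\mathsf F(\eps\xi),\label{eq:U}\\
 a+\eps G(a,\xi)=PU,\qquad a=Pa .\label{eq:a}
\end{gather}
\end{subequations}
By \eqref{eq:G}, if $\eps\nrm\xi s$ is smaller than a fixed number $r\le\min(r_s,r_{s-1})$, then \eqref{eq:a} determines $a$ as a smooth function of $(\eps\xi,U)$, and $\nrm ak\lesssim\nrm Uk$ for $3\le k\le s$.

With $W=(\xi,U)$, system \eqref{sys:fixed} thus has the form $\dt W+a(W)\cdot\nabla W=\mathcal R(W)$. The field $a(W)$ is divergence free and tangent to $\Gamma$. For fixed $\eps$, the maps $a$ and $\mathcal R$ are Lipschitz on bounded sets with $\eps\nrm\xi s<r$, both from $H^s$ to $H^s$ and from $H^{s-1}$ to $H^{s-1}$. The iteration
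\[
 \dt W^{n+1}+a(W^n)\cdot\nabla W^{n+1}=\mathcal R(W^n)
\]
is therefore, for a short time, bounded in $H^s$ and contracting in $H^{s-1}$. It gives a unique solution in $C_tH^s\cap C^1_tH^{s-1}$. This solution continues as long as $\nrm Ws$ stays bounded and $\eps\nrm\xi s\le r/2$.

Applying $P$ to \eqref{eq:xi} gives $\dt P\xi+P(a\cdot\nabla P\xi)=0$. So $\nrm{P\xi}0$ is conserved, and $\xi$ remains a gradient. By \eqref{eq:xi} and \eqref{eq:a},
\begin{equation}\label{eq:kin}
 (\dt+a\cdot\nabla)(x+\eps\xi)=U .
\end{equation}
Let $\varphi$ be the flow of $a$, and put $X=(\Id+\eps\xi)\circ\varphi$. Then $\dot X=U\circ\varphi$ by \eqref{eq:kin}, and $X_\#\ind=\rho_{\eps\xi}$. Hence \eqref{eq:U} says exactly that $X$ solves \eqref{eq:cold}.

\subsection{The slow, bulk and surface waves: Linear analysis}\label{sec:linear}

By \eqref{eq:expand}, the linear part of \eqref{sys:fixed} is
\begin{equation}\label{sys:linear}
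 \dt\xi=\frac1\eps QU,\qquad \dt U=-\frac1\eps A\xi .
\end{equation}
For a vector field $F$ in $\Omega$, define the corrected normal trace
\begin{equation}\label{def:beta}
 \beta F:=\bigl(F-\nabla\Delta_D^{-1}\dv F\bigr)\cdot\nu\big|_\Gamma .
\end{equation}
It has mean zero. We call $(\curl F,\dv F,\beta F)$ the {\bf generalized vorticity} of $F$. By \eqref{eq:dc1}, for $k\ge1$,
\begin{equation}\label{eq:equiv}
 \nrm Fk\simeq\nrm{\curl F}{k-1}+\nrm{\dv F}{k-1}+|\beta F|_{k-1/2}.
\end{equation}

For a function $c$ on $\Gamma$, let $\mathcal Sc:=g*(c\,\delta_\Gamma)$ be the single layer potential. Put
\[
 Sc:=\mathcal Sc|_\Gamma,\qquad
 Kc(x):=\int_\Gamma\nu(x)\cdot\nabla g(x-y)\,c(y)\,d\sigma(y),\qquad
 L:=\tfrac12+K .
\]
We use the following classical facts \cite{McLean,Miyanishi,MR}. The normal derivative of $\mathcal Sc$ from inside $\Omega$ is $Lc$, and Green's formula gives
\begin{equation}\label{eq:green}
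 \langle Sc,c'\rangle=\int_{\R^3}\nabla\mathcal Sc\cdot\nabla\mathcal Sc',\qquad
 \langle Sc,Lc'\rangle=\int_\Omega\nabla\mathcal Sc\cdot\nabla\mathcal Sc' .
\end{equation}
Moreover $\langle Sc,c\rangle\simeq|c|^2_{-1/2}$. The operators $S$ and $K$ are classical pseudodifferential operators of order $-1$. In an orthonormal principal frame, their principal symbols are
\[
 \frac1{2|\eta|}\qquad\text{and}\qquad-\frac{\kappa_1\eta_2^2+\kappa_2\eta_1^2}{4|\eta|^3},
\]
where $\kappa_1,\kappa_2$ are the principal curvatures. Under (H), $K$ is therefore elliptic.

Write $F=PF+\nabla q+\nabla h$, where $q=\Delta_D^{-1}\dv F$ and $h$ is harmonic with $\partial_\nu h=\beta F$. The field $\ind PF$ is divergence free in $\R^3$, the field $\ind\nabla q$ is a gradient in $\R^3$, and $-\dv(\ind\nabla h)=\beta F\,\delta_\Gamma$. Hence $AF=\nabla q+\nabla\mathcal S\beta F$, as in the spectral theory of the magnetization operator \cite{FP}. In other words,
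\begin{equation}\label{eq:diag}
 \curl AF=0,\qquad\dv AF=\dv F,\qquad\beta AF=L\beta F .
\end{equation}
Also $\curl QF=0$, $\dv QF=\dv F$ and $\beta QF=\beta F$. System \eqref{sys:linear} thus splits into
\begin{align*}
 &\text{slow variable:}&&\dt\curl U=0,\\
 &\text{bulk waves:}&&\eps\dt\dv\xi=\dv U,\qquad\eps\dt\dv U=-\dv\xi,\\
 &\text{surface waves:}&&\eps\dt\beta\xi=\beta U,\qquad\eps\dt\beta U=-L\beta\xi .
\end{align*}

The first two lines may be differentiated in any direction, as in \cite{BLT}. The third may not. The commutator of $L$ with a tangential derivative is of lower order, but it is multiplied by $1/\eps$. We need an elliptic operator of order one that commutes with $L$ exactly.

By \eqref{eq:green}, $K$ is symmetric for the inner product $\langle S\cdot,\cdot\rangle$. By ellipticity, its kernel is finite dimensional and consists of smooth functions. Let $\Pi$ be the projector onto this kernel that is orthogonal for $\langle S\cdot,\cdot\rangle$. Then $K+\Pi$ is elliptic, symmetric and injective, so
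\[
 J:=(K+\Pi)^{-1}
\]
is an invertible elliptic pseudodifferential operator of order one. It commutes with $L$ and is symmetric for $\langle S\cdot,\cdot\rangle$. For $k\ge1$, set
\begin{equation}\label{def:inner}
 (F,F')_k:=(\curl F,\curl F')_{H^{k-1}}+(\dv F,\dv F')_{H^{k-1}}+\langle SJ^k\beta F,J^k\beta F'\rangle .
\end{equation}

\begin{lm}\label{lm:inner}
The form \eqref{def:inner} is an inner product on $H^k(\Omega;\R^3)$, equivalent to the usual one. For this inner product, $P$ and $Q$ are orthogonal projectors and $A=AQ=QA$ is symmetric. There is $\delta>0$ such that
\begin{equation}\label{eq:gap}
 \delta\,(QF,QF)_k\le(AF,F)_k\le(QF,QF)_k .
\end{equation}
The eigenfields of $A$ span a dense subspace of $H^k$. The part of the spectrum in $(0,1/3]$ consists of finitely many eigenvalues of finite multiplicity, with smooth eigenfields.
\end{lm}

\begin{proof}
We have $\langle SJ^kc,J^kc\rangle\simeq|J^kc|^2_{-1/2}\simeq|c|^2_{k-1/2}$, so the equivalence follows from \eqref{eq:equiv}. The statements on $P$, $Q$ and the symmetry of $A$ follow from \eqref{eq:diag}, because $SL$ is symmetric and $L$ commutes with $J$.

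By \eqref{eq:green}, $0\le L\le1$ for $\langle S\cdot,\cdot\rangle$, and the kernel of $L$ is spanned by $S^{-1}1$. The orthogonal complement of this kernel is the space of mean-zero functions. It is invariant under $J$, because $S^{-1}1$ is an eigenfunction of $J$. Since $L-\frac12$ is compact, $L\ge\delta>0$ on this space. This proves \eqref{eq:gap}.

On the three summands $PF$, $\nabla q$ and $\nabla h$, the operator $A$ acts as $0$, as $1$, and as $L$ on mean-zero functions in $H^{k-1/2}(\Gamma)$. The remaining assertions follow from the spectral theorem for the compact operator $K$, which gains one derivative.
\end{proof}

In particular, $\omega=A^{1/2}$ is bounded and invertible on gradient fields in every $H^k$. The group $e^{i\tau\omega}$ is unitary for the complexification of \eqref{def:inner}.

\section{Uniform-in-$\eps$ estimates of the cold plasma with fast bulk and surface waves}\label{sec:uniform}

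For a solution $W=(\xi,U)$ of \eqref{sys:fixed}, define
\begin{equation}\label{def:energy}
 \En_k:=(U,U)_k+(A\xi,\xi)_k\simeq\nrm Wk^2 .
\end{equation}
The equivalence holds by Lemma \ref{lm:inner}, since $\xi=Q\xi$. The proof of Theorem \ref{thm:uniform} has four steps. We show that \eqref{def:inner} is compatible with transport, compare the slow waves with $v$, bound the fast waves in $H^{s-1}$, and close the estimate in $H^s$.

\subsection*{Estimates for the transport terms}

\begin{lm}\label{lm:transport}
Let $k\ge3$, $a=Pa\in H^k$ and $\Lambda\in\{I,A\}$. Put
\[
 m_k(a,F):=\nrm a3\nrm Fk+\nrm ak\nrm F3 .
\]
Then, for $F\in H^{k+1}$,
\begin{equation}\label{eq:static}
 |(a\cdot\nabla F,\Lambda F)_k|\lesssim m_k(a,F)\nrm Fk .
\end{equation}
If $a,F,H\in C_tH^k$ and $\dt F+a\cdot\nabla F=H$, then
\begin{equation}\label{eq:dynamic}
 \Bigl|\frac d{dt}(\Lambda F,F)_k-2(\Lambda F,H)_k\Bigr|\lesssim m_k(a,F)\nrm Fk .
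\end{equation}
\end{lm}

\begin{proof}
We first show that the generalized vorticity commutes with transport up to bounded terms. For $F\in H^k$ we claim that
\begin{align}
 \nrm{[\curl,a\cdot\nabla]F}{k-1}+\nrm{[\dv,a\cdot\nabla]F}{k-1}&\lesssim m_k(a,F),\label{eq:com1}\\
 |\beta(a\cdot\nabla F)-a\cdot\nabla_\Gamma\beta F|_{k-1/2}&\lesssim m_k(a,F).\label{eq:com2}
\end{align}
The commutators in \eqref{eq:com1} are products of $\nabla a$ and $\nabla F$, so \eqref{eq:com1} is Moser's inequality.

For \eqref{eq:com2}, write $F=\tilde F+\nabla q$ with $q=\Delta_D^{-1}\dv F$. Then $\dv\tilde F=0$ and $\tilde F\cdot\nu=\beta F$. Since $a$ is tangent to $\Gamma$,
\[
 \beta(a\cdot\nabla\tilde F)=a\cdot\nabla_\Gamma\beta F-\tilde F\cdot(a\cdot\nabla_\Gamma\nu)-\partial_\nu\Delta_D^{-1}(\partial_ia_j\,\partial_j\tilde F_i).
\]
The last two terms are bounded in $H^{k-1/2}(\Gamma)$ by $Cm_k(a,F)$. Next, $\beta(a\cdot\nabla\nabla q)$ is the normal trace of
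\[
 F^\sharp:=a\cdot\nabla\nabla q-\nabla\Delta_D^{-1}\dv(a\cdot\nabla\nabla q).
\]
The gradient of a function vanishing on $\Gamma$ has no tangential trace. Therefore
\[
 \dv F^\sharp=0,\qquad\curl F^\sharp=\nabla a_j\times\partial_j\nabla q,\qquad
 F^\sharp\times\nu=-\nabla q\times(a\cdot\nabla_\Gamma\nu).
\]
By \eqref{eq:dc2}, $\nrm{F^\sharp}k\lesssim m_k(a,F)$. This proves \eqref{eq:com2}.

It remains to treat the transport of each component. For $b=\curl F$ or $b=\dv F$, the usual energy estimate gives
\[
 |(a\cdot\nabla b,b)_{H^{k-1}}|\lesssim\bigl(\nrm{\nabla a}{L^\infty}\nrm b{k-1}+\nrm ak\nrm b{L^\infty}\bigr)\nrm b{k-1}.
\]
There is no boundary term, since $a\cdot\nu=0$.

For $c=\beta F$, we must bound $\langle a\cdot\nabla_\Gamma c,\mathcal Mc\rangle$, where $\mathcal M$ is $(J^k)^*SJ^k$ or $(J^k)^*SLJ^k$. In both cases $\mathcal M$ is symmetric, of order $2k-1$, with positive principal symbol. Hence $\mathcal M=\Sigma^*\Sigma+\mathcal M'$, with $\Sigma$ of order $k-\frac12$ and $\mathcal M'$ of order $2k-2$. It follows that
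\[
 \langle a\cdot\nabla_\Gamma c,\mathcal Mc\rangle
 =\langle[\Sigma,a\cdot\nabla_\Gamma]c,\Sigma c\rangle-\frac12\int_\Gamma|\Sigma c|^2\dv_\Gamma a
 +O\bigl(|a\cdot\nabla_\Gamma c|_{k-3/2}|c|_{k-1/2}\bigr).
\]
For a scalar pseudodifferential operator $\Sigma$ of order $\sigma>0$, the Kato--Ponce inequality \cite[section 3.6]{Taylor} states that
\[
 |[\Sigma,\phi]\phi'|_0\lesssim\nrm\phi{W^{1,\infty}}|\phi'|_{\sigma-1}+|\phi|_\sigma\nrm{\phi'}{L^\infty}.
\]
We write $a\cdot\nabla_\Gamma$ as a combination of fixed smooth tangent vector fields, with the components of $a$ as coefficients. The inequality then bounds the preceding expression by
\[
 C\bigl(|a|_{5/2}|c|_{k-1/2}+|a|_{k-1/2}|c|_{5/2}\bigr)|c|_{k-1/2}.
\]
This proves \eqref{eq:static}.

In the setting of \eqref{eq:dynamic}, estimates \eqref{eq:com1} and \eqref{eq:com2} show that each of $\curl F$, $\dv F$ and $\beta F$ solves a transport equation whose source is as regular as the unknown. The same computations apply, and they are justified at this regularity by Friedrichs' mollification lemma.
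\end{proof}

We apply \eqref{eq:dynamic} to \eqref{eq:xi} with $\Lambda=A$ and to \eqref{eq:U} with $\Lambda=I$, and we use \eqref{eq:expand}. The terms of order $1/\eps$ cancel, because $(A\xi,QU)_k=(U,A\xi)_k$. Also $(A\xi,G(a,\xi))_k=0$, because $G=PG$. Therefore, for $k\in\{s-1,s\}$,
\begin{equation}\label{eq:energy}
 \frac d{dt}\En_k\le-2(U,B(\xi,\xi))_k+C\,m_k(a,W)\nrm Wk+C\eps\nrm Wk^4 .
\end{equation}

\bigskip

Fix $T<T^*$, and let $M>\En_s(0)$ be a number to be chosen. Let $[0,T_\eps]\subset[0,T]$ be the largest interval on which the solution exists and $\En_s\le M$. In the rest of this section we work on $[0,T_\eps]$, and $\eps$ is small depending on $M$. The symbol $O_M(\eps)$ denotes a quantity bounded by $C(M)\eps$. The symbol $C_0$ denotes constants that depend on $V$, $s$, $T$, $v$ and the data, but \emph{not} on $M$ or $\eps$.

\subsection*{Estimates for the slow waves}

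We use Kelvin's circulation theorem. Put $\mu:=(I+\eps D\xi)^\top U$. By \eqref{eq:kin},
\[
 (\dt+a\cdot\nabla)\partial_i(x+\eps\xi)=\partial_iU-\partial_ia_j\,\partial_j(x+\eps\xi).
\]
Together with \eqref{eq:U} and \eqref{eq:Fgrad}, this gives
\[
 \dt\mu+a\cdot\nabla\mu+(Da)^\top\mu=\nabla\Bigl(\frac{|U|^2}2-\frac{\Theta(\eps\xi)}{\eps^2}\Bigr).
\]
Now $a\cdot\nabla\mu+(Da)^\top\mu=\curl\mu\times a+\nabla(a\cdot\mu)$. So $\tilde a:=P\mu$ satisfies
\[
 \dt\tilde a+P(\curl\tilde a\times a)=0 .
\]
By \eqref{eq:a} and \eqref{eq:G}, the fields $\tilde a$, $a$ and $PU$ differ from each other by $O_M(\eps)$ in $H^{s-1}$. Consequently
\[
 \dt\tilde a+P(\tilde a\cdot\nabla\tilde a)=O_M(\eps),\qquad\tilde a(0)=v(0)+O_M(\eps)\qquad\text{in }L^2(\Omega).
\]
Subtracting \eqref{eq:euler} and testing with $\tilde a-v$, we get
\[
 \frac d{dt}\nrm{\tilde a-v}0\le\nrm{\nabla v}{L^\infty}\nrm{\tilde a-v}0+O_M(\eps).
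\]
Gronwall's lemma and interpolation with the $H^s$ bound yield
\begin{equation}\label{eq:slow}
 \nrm{PU-v}0=O_M(\eps),\qquad\nrm{PU-v}{s-1}+\nrm{a-v}{s-1}\le C(M)\eps^{1/s}.
\end{equation}
In particular,
\begin{equation}\label{eq:slowbound}
 \nrm{PU}{s-1}+\nrm a{s-1}\le C_0 .
\end{equation}

\subsection*{Estimates for the fast waves}

Three fast waves may be in resonance. However, one of them must then have a low frequency, and such waves are controlled by the physical energy.

Let $\Pi_\lo$ be the spectral projector of $A$ for $(0,1/3]$, and let $\Pi_\hi:=Q-\Pi_\lo$. These projectors are orthogonal both in $L^2$ and for \eqref{def:inner}, since $A$ is symmetric for both inner products. We write $U_\lo=\Pi_\lo U$, and so on.

Define
\[
 \mathcal V(\chi):=\int_\Omega V(x+\chi(x))\,dx+\frac12\iint_{\Omega\times\Omega}g\bigl(x-y+\chi(x)-\chi(y)\bigr)\,dx\,dy .
\]
Its $L^2$ gradient is $\mathsf F$. Equation \eqref{eq:cold} conserves $\frac12\nrm{\dot X}0^2+\eps^{-2}\mathcal V(X-\Id)$. Since $\varphi$ preserves volume, this quantity equals $\frac12\nrm U0^2+\eps^{-2}\mathcal V(\eps\xi)$. By \eqref{eq:expand},
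\begin{equation}\label{eq:L2}
 \nrm U0^2+(A\xi,\xi)_{L^2}=\nrm{U_\inn}0^2+(A\xi_\inn,\xi_\inn)_{L^2}+O_M(\eps).
\end{equation}
The range of $\Pi_\lo$ is finite dimensional and consists of smooth fields, and $A\ge\delta$ on it. Hence
\begin{equation}\label{eq:low}
 \nrm{U_\lo}{s-1}+\nrm{\xi_\lo}{s-1}\le C_0 .
\end{equation}

We next claim that
\begin{equation}\label{eq:nonres}
 \int_0^t\bigl(U_\hi,B(\xi_\hi,\xi_\hi)\bigr)_{s-1}\,dt'=O_M(\eps).
\end{equation}
Let $\mathcal X$ be the complexification of $\Pi_\hi H^{s-1}$, and put $z^\pm:=U_\hi\pm i\omega\xi_\hi$. By \eqref{sys:fixed} and \eqref{eq:expand},
\begin{equation}\label{eq:zpm}
 \dt z^\pm=\pm\frac i\eps\omega z^\pm+O_M(1)\qquad\text{in }\mathcal X .
\end{equation}
The integrand in \eqref{eq:nonres} is a sum of eight terms $\Upsilon(z^{\sigma_1},z^{\sigma_2},z^{\sigma_3})$, where $\sigma_n\in\{+,-\}$ and $\Upsilon$ is a bounded trilinear form on $\mathcal X$. Fix one of these terms. On the Banach space of bounded trilinear forms, let $\mathcal L_n$ be the operator that applies $i\sigma_n\omega$ to the $n$-th argument.

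The three operators $\mathcal L_n$ commute, and the spectrum of $\mathcal L_n$ lies in $i\sigma_n[1/\sqrt3,1]$. The spectrum of $\mathcal L:=\mathcal L_1+\mathcal L_2+\mathcal L_3$ lies in the sum of these three sets. This sum does not contain $0$, since $2/\sqrt3>1$. So $\mathcal L$ is invertible, and \eqref{eq:zpm} gives
\[
 \Upsilon(z^{\sigma_1},z^{\sigma_2},z^{\sigma_3})
 =\eps\frac d{dt}\Bigl[(\mathcal L^{-1}\Upsilon)(z^{\sigma_1},z^{\sigma_2},z^{\sigma_3})\Bigr]+O_M(\eps).
\]
Integrating in time proves \eqref{eq:nonres}.

Now insert $U=PU+U_\lo+U_\hi$ and $\xi=\xi_\lo+\xi_\hi$ in $(U,B(\xi,\xi))_{s-1}$. Apart from the term in \eqref{eq:nonres}, every term contains one of $PU$, $U_\lo$ and $\xi_\lo$. By \eqref{eq:slowbound} and \eqref{eq:low}, these terms are bounded by $C_0\En_{s-1}$. Since $s-1\ge3$, \eqref{eq:slowbound} also gives $m_{s-1}(a,W)\le C_0\nrm W{s-1}$. Thus \eqref{eq:energy} implies
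\[
 \En_{s-1}(t)\le\En_{s-1}(0)+C_0\int_0^t\En_{s-1}\,dt'+O_M(\eps).
\]
By Gronwall's lemma,
\begin{equation}\label{eq:mid}
 \nrm W{s-1}\le C_0 .
\end{equation}

\subsection*{Closing the estimates}

Take $k=s$ in \eqref{eq:energy}. We use \eqref{eq:tame}, the bound $\nrm as\lesssim\nrm Us$, and the bound $\nrm a3+\nrm W3\le C_0$ given by \eqref{eq:slowbound} and \eqref{eq:mid}. This yields
\[
 \frac d{dt}\En_s\le C_0\En_s+O_M(\eps).
\]
Hence $\En_s\le(\En_s(0)+1)e^{C_0T}$ on $[0,T_\eps]$ for small $\eps$. Since $C_0$ does not depend on $M$, we may choose $M:=2(\En_s(0)+1)e^{C_0T}$. Then $\En_s\le M/2$ on $[0,T_\eps]$, and the continuation criterion of section \ref{sec:fixed} forces $T_\eps=T$. Theorem \ref{thm:uniform} is proved.

\section{Convergence theory}\label{sec:convergence}

From now on $M$ is fixed, and all constants are independent of $\eps$, $N$ and $f$. By \eqref{eq:uniform} and \eqref{sys:fixed},
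\begin{equation}\label{eq:bounds}
 \nrm{(\xi,U,a)}s+\nrm{(\eps\dt\xi,\eps\dt U)}{s-1}\le C\qquad\text{on }[0,T].
\end{equation}

\subsection{Convergence theory: Part 1, the cold plasma}\label{sec:part1}

The assertions of Theorem \ref{thm:waves} on $PU$ are contained in \eqref{eq:slow}. For the fast waves we use Schochet's filtering \cite{Schochet}. Let $z:=QU+i\omega\xi$, so that $QU=\operatorname{Re}z$ and $\xi=\omega^{-1}\operatorname{Im}z$. Define
\begin{align*}
 \mathcal N(v,z):={}&Q\bigl(v\cdot\nabla(v+\operatorname{Re}z)\bigr)+i\omega Q\bigl(v\cdot\nabla\omega^{-1}\operatorname{Im}z\bigr)\\
 &+QB(\omega^{-1}\operatorname{Im}z,\omega^{-1}\operatorname{Im}z),\\
 \mathcal N_\tau(v,z):={}&e^{-i\tau\omega}\mathcal N(v,e^{i\tau\omega}z).
\end{align*}
By \eqref{sys:fixed}, \eqref{eq:expand} and \eqref{eq:slow}, the filtered variable $Z^\eps:=e^{-it\omega/\eps}z$ satisfies
\begin{equation}\label{eq:filtered}
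 \dt Z^\eps+\mathcal N_{t/\eps}(v,Z^\eps)\to0\qquad\text{in }C([0,T];H^{s-1}(\Omega)).
\end{equation}
More precisely, the left-hand side is bounded in $H^{s-1}$ and tends to zero in $H^{s-2}$ by \eqref{eq:slow}, which is all that we use below.\footnote{The convergence in $H^{s-1}$ also holds. The only term in question is $Q(v\cdot\nabla(PU-v))$. Its divergence is $\partial_iv_j\,\partial_j(PU-v)_i$, so it loses no derivative and tends to zero in $H^{s-1}$ by \eqref{eq:dc1}. All other error terms contain $a-v$ undifferentiated, or a factor $\eps$.}

For $k\in\{s-1,s\}$, the maps $\mathcal N_\tau$ are Lipschitz on bounded sets from $H^k\times H^k$ to $H^{k-1}$, uniformly in $\tau$. If $z$ is a finite sum of eigenfields, then $\tau\mapsto\mathcal N_\tau(v,z)$ is almost periodic in $H^{k-1}$, because the eigenfields span a dense subspace. By density, the same is true for every $z\in H^k$. So the mean
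\[
 \overline{\mathcal N}(v,z):=\lim_{R\to\infty}\frac1R\int_0^R\mathcal N_\tau(v,z)\,d\tau
\]
exists in $H^{k-1}$.

The family $Z^\eps$ is bounded in $H^s$ and uniformly Lipschitz in time with values in $H^{s-1}$. A subsequence therefore converges in $C([0,T];H^{s-1})$ to some $Z\in L^\infty(0,T;H^s)$. We integrate \eqref{eq:filtered} in time, replace $Z^\eps$ by $Z$, and approximate $(v,Z)$ uniformly in $H^{s-1}$ by step functions of time. In the limit,
\begin{equation}\label{eq:limit}
 \dt Z+\overline{\mathcal N}(v,Z)=0,\qquad Z(0)=QU_\inn+i\omega\xi_\inn .
\end{equation}

Let $Z_1,Z_2\in L^\infty(0,T;H^s)$ be two solutions of \eqref{eq:limit}, and put $Z'=Z_1-Z_2$. Write $e^{i\tau\omega}Z'=U'+i\omega\xi'$, where $U'$ and $\xi'$ are real gradient fields. Since $e^{i\tau\omega}$ is unitary, the transport terms contribute
\[
 (v\cdot\nabla U',U')_{s-1}+(v\cdot\nabla\xi',A\xi')_{s-1}
\]
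to $\operatorname{Re}(\mathcal N_\tau(v,Z_1)-\mathcal N_\tau(v,Z_2),Z')_{s-1}$. By \eqref{eq:static}, this is at most $C\nrm{Z'}{s-1}^2$ in absolute value. The term with $B$ obeys the same bound. Averaging in $\tau$ and using Gronwall's lemma, we get $Z'=0$. Hence the whole family $Z^\eps$ converges.

Finally, the left-hand side of \eqref{eq:L2} equals $\nrm{PU}0^2+\nrm{Z^\eps}0^2$, and $\nrm{v(t)}0$ is constant. So $\nrm{Z(t)}0$ is constant. Theorem \ref{thm:waves} is proved.

\subsection{Convergence theory: Part 2, the kinetic and particle systems}\label{sec:part2}

Let $s\ge5$. We use the modulated energy of \cite{Brenier00,Serfaty}, with the confinement term introduced in \cite{BCGM,RSlake}. The reference state is now the oscillating cold plasma \eqref{def:bar}, and the confinement term has to move with its boundary.

By \eqref{eq:bounds}, $\bar u$ is uniformly Lipschitz and is supported in a fixed ball. Also $\frac12\le\nrm{\bar\rho}{L^\infty}\le2$ and $\dt\bar\rho+\dv(\bar\rho\bar u)=0$.

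\subsubsection*{Two properties of the potential energy}

The first property is coercivity. For every compactly supported Lipschitz function $h$,
\begin{equation}\label{eq:coercive}
 \mathcal F\ge\tfrac12N^{-2/3},\qquad
 \Bigl|\int h\,d(\rho-\bar\rho)\Bigr|\le C\bigl(\nrm{\nabla h}{L^2}+\nrm{\nabla h}{L^\infty}\bigr)\mathcal F^{1/2}.
\end{equation}
For $N=\infty$ this is clear, since $\mathcal F=\frac12\nrm{\nabla g*(\rho-\bar\rho)}{L^2}^2$. For finite $N$ we recall the standard smearing argument. Let $\rho'$ be obtained from $\rho$ by spreading each charge uniformly on the sphere of radius $\lambda=N^{-1/3}$ around it. By Newton's theorem, this replaces $g$ by $\min(g,(4\pi\lambda)^{-1})$. Therefore the mutual energies do not increase, and the self-energies add up to $(4\pi\lambda N)^{-1}$. Moreover
\[
 \int g*\bar\rho\,d(\rho-\rho')\le2\int_{|x|<\lambda}g\,dx=\lambda^2 .
\]
It follows that $\mathcal F\ge\frac12\nrm{\nabla g*(\rho'-\bar\rho)}{L^2}^2+\frac12N^{-2/3}$. Together with $|\int h\,d(\rho-\rho')|\le\lambda\nrm{\nabla h}{L^\infty}$, this gives \eqref{eq:coercive}.

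The second property is the commutator estimate
\begin{equation}\label{eq:RS}
 \Bigl|\iint_{x\ne y}(\bar u(x)-\bar u(y))\cdot\nabla g(x-y)\,d(\rho-\bar\rho)^{\otimes2}\Bigr|\le C\nrm{\nabla\bar u}{L^\infty}\mathcal F .
\end{equation}
For finite $N$, this is the Coulomb case of \cite[Theorem 1.1]{RScomm}. That theorem applies to any Lipschitz field, any distinct points, and any bounded probability density $\bar\rho$ with $N\nrm{\bar\rho}{L^\infty}>1$. It bounds the left-hand side by $C\nrm{\nabla\bar u}{L^\infty}$ times the sum of the first term of \eqref{def:F} and $C\nrm{\bar\rho}{L^\infty}^{1/3}N^{-2/3}$. By \eqref{eq:coercive}, this sum is at most $C\mathcal F$. For $N=\infty$, put $\Phi=g*(\rho-\bar\rho)$. Then \eqref{eq:RS} follows by integration by parts from
\[
 \Delta\Phi\,\nabla\Phi=\dv\bigl(\nabla\Phi\otimes\nabla\Phi-\tfrac12|\nabla\Phi|^2I\bigr).
\]

\subsubsection*{The moving confinement}

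Write $D_t:=\dt+\bar u\cdot\nabla$ and $\bar\Theta:=V+g*\bar\rho$, so that $\bar\Theta\circ Y=\Theta(\eps\xi)$. We subtract from $\bar\Theta$ a smooth extension of its values inside the plasma:
\[
 \vartheta:=\Ext\bigl(\Theta(\eps\xi)|_\Omega\bigr),\qquad
 \zeta:=\bar\Theta-\vartheta\circ Y^{-1},\qquad
 R:=D_t\bar u+\frac1{\eps^2}\nabla(\bar\Theta-\zeta).
\]
The function $\zeta$ is $C^1$ in $(t,x)$.

\begin{lm}\label{lm:zeta}
For small $\eps$, on $[0,T]\times\R^3$,
\begin{equation}\label{eq:zeta}
 \tfrac12\zeta_0\le\zeta\circ Y\le2\zeta_0,\qquad|D_t\zeta|\le C\zeta,\qquad|R|^2\le C\eps^{-2}\zeta .
\end{equation}
\end{lm}

\begin{proof}
Let $d:=\min(\dist(\cdot,\Omega),1)$. The function $\zeta_0$ belongs to $C^1(\R^3)$, vanishes in $\Omega$, and is smooth up to $\Gamma$ from outside. Since $\Delta V=1$ in $\overline\Omega$, the outer trace of $\partial_\nu^2\zeta_0$ equals $1$. Together with (H), this gives
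\begin{equation}\label{eq:d2}
 \zeta_0\ge c\,d^2\qquad\text{in }\R^3,\quad\text{for some }c>0 .
\end{equation}

We have $\zeta\circ Y=\zeta_0+\gamma$, where
\[
 \gamma:=\bigl(\Theta(\eps\xi)-\zeta_0\bigr)-\Ext\bigl((\Theta(\eps\xi)-\zeta_0)|_\Omega\bigr).
\]
Apply Lemma \ref{lm:force}(i) with $k=s$ and with $k=s-1$. By \eqref{eq:bounds} and $s\ge5$,
\[
 \nrm\vartheta{H^s(\R^3)}+\nrm\gamma{C_b^3(\R^3\setminus\Omega)}\le C\eps,\qquad
 \nrm{\dt\gamma}{C_b^2(\R^3\setminus\Omega)}\le C .
\]
The function $\gamma$ is $C^1$ in $\R^3$ and vanishes in $\Omega$. So $\gamma$ and $\dt\gamma$ vanish on $\Gamma$ together with their gradients. Taylor's formula gives $|\gamma|\le C\eps d^2$ and $|\dt\gamma|\le Cd^2$. With \eqref{eq:d2}, this proves the first inequality in \eqref{eq:zeta}.

Put $b:=(DY)^{-1}\Ext(U-\eps\dt\xi)$. The chain rule gives
\[
 (D_th)\circ Y=(\dt+b\cdot\nabla)(h\circ Y)
\]
for any function $h$. By \eqref{eq:bounds}, $b$ is bounded in $H^{s-1}(\R^3)\subset C_b^2(\R^3)$, and it is supported in a fixed ball. By \eqref{eq:kin}, $b=a$ in $\Omega$, so $b$ is tangent to $\Gamma$.

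The function $b\cdot\nabla(\zeta_0+\gamma)$ is thus bounded in $C_b^2(\R^3\setminus\Omega)$, and it vanishes in $\overline\Omega$. Its gradient from outside also vanishes on $\Gamma$. Indeed, $\nabla(\zeta_0+\gamma)$ vanishes on $\Gamma$, and hence so does its derivative along the tangent field $b$. Therefore
\[
 |(D_t\zeta)\circ Y|\le|\dt\gamma|+|b\cdot\nabla(\zeta_0+\gamma)|\le Cd^2,
\]
which gives the second inequality.

Finally,
\[
 R\circ Y=(\dt+b\cdot\nabla)\Ext U+\eps^{-2}(DY)^{-\top}\nabla\vartheta .
\]
This is $O(1/\eps)$ in $H^{s-1}(\R^3)\subset W^{1,\infty}(\R^3)$. It vanishes in $\Omega$, by \eqref{eq:U} and \eqref{eq:Fgrad}. Hence $|R\circ Y|\le Cd/\eps$, and the third inequality follows.
\end{proof}

\subsubsection*{Conclusion}

By \eqref{eq:zeta}, $\mathcal H$ is comparable to
\[
 \widetilde{\mathcal H}:=\frac12\int|p-\bar u|^2\,df+\frac{\mathcal F}{\eps^2}+\frac1{\eps^2}\int\zeta\,d\rho .
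\]
Let $\Phi:=g*(\rho-\bar\rho)$, with the self-interaction omitted at the position of a particle. In both \eqref{eq:newton} and \eqref{eq:vp}, the measure $f$ is transported by $\dot x=p$, $\dot p=-\eps^{-2}\nabla(\bar\Theta+\Phi)$. Using also the continuity equation for $\bar\rho$, we find
\begin{align*}
 \frac d{dt}\,\frac12\int|p-\bar u|^2\,df
 &=-\int(p-\bar u)\cdot\Bigl[(p-\bar u)\cdot\nabla\bar u+D_t\bar u+\frac{\nabla\bar\Theta+\nabla\Phi}{\eps^2}\Bigr]\,df,\\
 \frac d{dt}\mathcal F&=\int p\cdot\nabla\Phi\,df-\int\bar u\cdot\nabla\Phi\,d\bar\rho,\\
 \frac d{dt}\int\zeta\,d\rho&=\int D_t\zeta\,d\rho+\int(p-\bar u)\cdot\nabla\zeta\,df .
\end{align*}
Adding these identities, with the weights in $\widetilde{\mathcal H}$, and symmetrizing the double integral gives
\begin{align*}
 \frac d{dt}\widetilde{\mathcal H}={}&-\int(p-\bar u)\cdot\bigl[(p-\bar u)\cdot\nabla\bar u\bigr]\,df
 -\int(p-\bar u)\cdot R\,df+\frac1{\eps^2}\int D_t\zeta\,d\rho\\
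 &+\frac1{2\eps^2}\iint_{x\ne y}(\bar u(x)-\bar u(y))\cdot\nabla g(x-y)\,d(\rho-\bar\rho)^{\otimes2}.
\end{align*}
Each term is bounded by $C\widetilde{\mathcal H}$, by the uniform Lipschitz bound on $\bar u$, \eqref{eq:zeta} and \eqref{eq:RS}. Gronwall's lemma gives \eqref{eq:H}.

For $h$ as in Theorem \ref{thm:kinetic}, write
\begin{align*}
 \int h\,df={}&\int\bigl(h(x,p)-h(x,\bar u)\bigr)\,df+\int h(x,\bar u)\,d(\rho-\bar\rho)\\
 &+\int_\Omega h(x+\eps\xi,U)\,dx .
\end{align*}
The first term is $O(\mathcal H^{1/2})$. The second is $O(\eps\mathcal H^{1/2})$ by \eqref{eq:coercive}. The third equals $\int_\Omega h(x,U)\,dx+O(\eps)$. This proves \eqref{eq:test}.

Suppose now that $\eps\to0^+$ and $\mathcal H(0)\to0$. Taking $h$ independent of $p$, and then linear in $p$, we obtain $\rho\to\ind$ and $j-U\ind\to0$ in distributions. We have $PU\to v$ by \eqref{eq:rate}. By \eqref{eq:xi}, $QU=\eps\bigl(\dt\xi+Q(a\cdot\nabla\xi)\bigr)$, so $\ind QU\to0$ in distributions after an integration by parts in time. Hence $j\to v\ind$, and Theorem \ref{thm:kinetic} is proved.

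\end{document}
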